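\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\vv}{\mathbf v}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\area}{area}

\begin{document}
\begin{abstract}
We prove that for every large $T$, the Eisenstein series with spectral parameter $T$ has $\gg T^2$ nodal domains in any fixed open subset of the modular surface. This order of magnitude is optimal. The proof combines the resonance method with polynomial partitioning. We also count sign changes on shrinking segments of the imaginary axis.
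\end{abstract}
\title{The order of the number of nodal domains of the Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and statement of results}
A nodal domain of a real Laplace eigenfunction is a connected component of the set where the eigenfunction does not vanish. On a surface with chaotic geodesic flow, Bogomolny and Schmit \cite{BS} predict that the number of nodal domains is asymptotically proportional to the eigenvalue. Lower bounds of this order are known for random spherical harmonics \cite{NS}, for certain toral eigenfunctions \cite{Bourgain,BW}, and for sums of two distorted plane waves on some surfaces of infinite area \cite{Ingremeau}.

On $\mathbb X=SL_2(\mathbb Z)\backslash\mathbb H$ the problem was taken up by Ghosh, Reznikov, and Sarnak \cite{GRS}. We consider the real-valued Eisenstein series
\[
E_T^*(z)=\mu E(z,\tfrac12+iT),\qquad \mu=\frac{\theta(1/2+iT)}{|\theta(1/2+iT)|},\qquad \theta(s)=\pi^{-s}\Gamma(s)\zeta(2s).
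\]
Jung and Young \cite{JY} proved that for $\nu<1/51$, the function $E_T^*(iy)$ changes sign in intervals of length $T^{-\nu}$ in $[1,3]$. This gives $\gg T^\nu$ sign changes and, by reflection symmetry, $\gg T^\nu$ nodal domains. Zenz \cite{Zenz} recently improved both counts to $T^{1/3-\eps}$. Kelmer, Kontorovich, and Lutsko \cite{KKL}, building on Ki \cite{Ki}, obtain $T^{1-\eps}$ from an unproved $L^p$ restriction bound. These arguments detect only the domains that meet the axis of symmetry, of which about $T$ are expected.

Our main result reaches the order predicted by Bogomolny and Schmit, unconditionally and with no exceptional values of $T$.

\begin{theorem}\label{thm:nodal}
There is an absolute constant $c>0$ with the following property. If $\Omega\subset\mathbb X$ is open and relatively compact, then for all $T\ge T_0(\Omega)$, at least $c\area(\Omega)T^2$ nodal domains of $E_T^*$ are contained in $\Omega$.
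\end{theorem}

By the Faber--Krahn inequality, a nodal domain contained in $\Omega$ has area $\gg_\Omega T^{-2}$. The number of such domains is therefore $\asymp_\Omega T^2$. Along the axis, we improve both the spacing and the count in the theorem of Jung and Young.

\begin{theorem}\label{thm:sign}
Fix $0<\nu<1/51$. There is an absolute constant $C$ such that the following holds for all large $T$ and all intervals $I\subset[1,3]$.
\begin{enumerate}
\item If $|I|\ge CT^{-1/2}$, then $E_T^*(iy)$ changes sign in $I$.
\item If $|I|\ge T^{-\nu}$, then $E_T^*(iy)$ has $\gg |I|\,T$ sign changes in $I$.
\end{enumerate}
\end{theorem}

The reflection argument of \cite{GRS}, as applied in \cite[Corollary 1.2]{JY}, now gives:

\begin{corollary}
The segment $\{iy:1\le y\le3\}$ meets $\gg T$ nodal domains of $E_T^*$.
\end{corollary}

\begin{remark}
We do not obtain the asymptotic formula predicted in \cite{BS}, and our constant $c$ is extremely small.
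\end{remark}

\section{Horocyclic waves and resonators}
This section is an informal guide, and the proofs do not depend on it.

\subsection{Background}
On a compact set, $E_T^*$ is essentially a sum of waves indexed by the primitive vectors $v\in\mathbb Z^2$ with $|v|^2\ll T$. The wave $v$ has amplitude about $1/|v|$. Thus $E_T^*$ has mean square of order $\log T$, and the waves with $|v|^2\le T^\alpha$ supply a proportion $\alpha$ of it. Following Bourgain \cite{Bourgain}, we regard the waves as random variables by evaluating them at a random point. As in the barrier argument of Nazarov and Sodin \cite{NS}, a nodal domain appears wherever $E_T^*$ resembles a multiple of the radial Bessel function.

\subsection{Detecting nodal domains}
We force this resemblance with a weight $|R|^2$, in the spirit of Soundararajan's resonance method \cite{Sound}. Suppose that $R$ has degree $k_j\asymp4^j$ in a block of waves with $|v|^2\le T^{\alpha_j}$, for $1\le j\le J$. Then the weight can shift $E_T^*/\sqrt{\log T}$ by about $\sum_j(k_j\alpha_j)^{1/2}$. We want this shift to be a large constant. The degree of $R$ stays bounded as $T\to\infty$, and this is why we get a positive proportion of points.

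The difficulty is that the frequencies of the monomials in $R$ must be well separated. They are rational functions of the base point, and two of them may be tangent to a high order. Polynomial partitioning shows that \emph{most} of them are separated, provided that $\sum_j jk_j\alpha_j$ is small (Section \ref{sec:partition}). The other monomials can be deleted without changing the limiting distribution (Section \ref{sec:means}). The two requirements are just compatible. If $k_j\alpha_j=\lambda^2/j^2$, then the shift is about $\lambda\log J$, while the sum that must be small is about $\lambda^2\log J$.

\section{Statement of the local result}
We identify $\R^2$ with $\mathbb C$. For $z=x+iy\in\mathbb H$ and $w\in\R^2$, put $z_w=z+yw/T$.

\begin{theorem}\label{thm:main}
Let $f$ be a real solution of $\partial_1^2f+\partial_2^2f+f=0$ on $\R^2$, let $B\subset\R^2$ be a closed disc, and let $\eps>0$. There are $M,c>0$, depending only on $f,B,\eps$, with the following property. For each disc $\Omega\Subset\mathbb H$ and all large $T$, the points $z\in\Omega$ satisfying
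\[
\Big\|\,w\mapsto \frac{E_T^*(z_w)}{M\sqrt{\log T}}-f(w)\Big\|_{C^1(B)}<\eps
\]
form a set of area at least $c\area(\Omega)$.
\end{theorem}

In particular, every finite configuration of regular closed nodal curves of such an $f$ is reproduced $\gg T^2$ times in the nodal set of $E_T^*$, up to isotopy.

\section{Notation and basic lemmas}
\subsection{Notation}
Throughout, $z$ lies in a fixed compact subset of $\mathbb H$, and
\[
s=\tfrac12+iT,\qquad \kappa=\tfrac1{2000},\qquad \beta=\tfrac{\kappa}{1000},\qquad Y=T^\beta,\qquad \tau=T^{-\kappa/4}.
\]
A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for every $A$. Let $\mathcal L=(\mathbb Z^2\setminus\{0\})/\pm1$, and let $\mathcal P\subset\mathcal L$ consist of the primitive vectors. For $v=(c,d)$, set
\[
Q_v(z)=\frac{|cz+d|^2}{y},\qquad b_v=\log Q_v,\qquad \xi_v=y(\partial_xb_v+i\partial_yb_v)=-i\,\frac{cz+d}{c\bar z+d}.
\]
Then $Q_v\asymp|v|^2$, and each derivative of $b_v$ is bounded uniformly in $v$. We have $\Delta b_v=1$, where $\Delta=y^2(\partial_x^2+\partial_y^2)$. The map $\R v\mapsto\xi_v(z)$ is a bi-Lipschitz bijection from the projective line to the unit circle.

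Primitive vectors have density $6/\pi^2$ in every sector, and $v\mapsto(cz+d)/\sqrt y$ preserves area. So for $0\le\alpha'<\alpha$ and continuous $\phi$, partial summation gives
\begin{equation}\label{eq:equi}
\frac1{\log T}\sum_{\substack{v\in\mathcal P\\T^{\alpha'}<|v|^2\le T^\alpha}}\frac{\phi(\xi_v(z))}{Q_v(z)}\longrightarrow\frac3\pi(\alpha-\alpha')\int\phi(\xi)\,d\xi
\end{equation}
uniformly in $z$. Here $d\xi$ is the uniform probability measure on the circle.

\subsection{Elementary lemmas}
\begin{lemma}\label{lem:phase}
Let $0<h\le T^{-1/2}$. Let $a$ be supported in the ball of radius $h$ about $x_0\in\R^n$, with derivatives of order $j\ge0$ of size $O_j(h^{-j})$. Let $\Phi$ be real, with bounded derivatives of each positive order. Then
\[
\int ae^{iT\Phi}\ll_A h^n(1+Th|\nabla\Phi(x_0)|)^{-A}.
\]
\end{lemma}
\begin{proof}
Since $Th^2\le1$, the nonlinear part of the phase can be absorbed into $a$. Now integrate by parts.
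\end{proof}

\begin{lemma}\label{lem:sublevel}
Let $G(x,y)$ be a real rational function of bounded degree, regular on a fixed disc. The part of the disc where $|G|\le a$ and $|\nabla G|\ge b$ has area $O(a/b)$.
\end{lemma}
\begin{proof}
On a horizontal line, the set where $|G_x|\ge b/2$ is a union of $O(1)$ intervals. In each of them, $|G|\le a$ holds on a set of length $O(a/b)$. Argue in the same way with $G_y$ on vertical lines.
\end{proof}

\subsection{Quoted results}
We use the classical bounds $\zeta(\frac12+it)\ll t^{1/6+\eps}$ and $1/\zeta(1+it)\ll t^\eps$ for $t\ge1$. We also use van der Corput's estimate \cite[Theorem 5.13]{Titchmarsh}: if $k\ge2$ is fixed and $|F^{(k)}|\asymp\lambda$ on an interval of length $N\ge1$, then the sum over the integers in that interval satisfies
\begin{equation}\label{eq:vdc}
\sum_je^{iF(j)}\ll N\lambda^{1/(2^k-2)}+N^{1-2^{2-k}}\lambda^{-1/(2^k-2)}.
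\end{equation}

\begin{proposition}[Luo and Sarnak \cite{LS}]\label{prop:LS}
For each disc $\Omega\Subset\mathbb H$, the integral $\int_\Omega E_T^*(z)^2y^{-2}dx\,dy$ is asymptotic to an absolute constant times $\area(\Omega)\log T$.
\end{proposition}

\begin{proposition}[Guth \cite{Guth}]\label{prop:Guth}
Let $\mathcal W$ be a finite set of $r$-dimensional varieties in $\R^n$, each defined by at most $m$ equations of degree at most $d$. For each $D\ge1$ there is a nonzero polynomial $F$ of degree at most $D$ such that every component of $\{F\ne0\}$ meets at most $C(d,m,n)D^{r-n}|\mathcal W|$ members of $\mathcal W$.
\end{proposition}

The last result is needed only for Theorem \ref{thm:sign}(2). We state it in the variable $u=\log y$.

\begin{proposition}[{Jung and Young \cite[Theorem 3.2]{JY}}]\label{prop:JY}
Fix $0<\nu<1/51$ and a nonzero smooth bump function $\psi_0\ge0$. Suppose that $\psi(u)=\psi_0(T^\nu(u-u_0))$ is supported in $[0,\log3]$, and put $g(u)=\psi(u)E_T^*(ie^u)$. Then, uniformly in $u_0$ and for bounded $\alpha$,
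\[
\int g(u)g(u+\alpha/T)\,du=\Big(\frac{12}\pi J_0(\alpha)+o(1)\Big)\log T\int\psi(u)^2du.
\]
\end{proposition}

\section{Initial developments}
Call $v\in\mathcal P$ \emph{short} if $|v|^2\le Y$. Let $\mathcal L'$ be the set of $v\in\mathcal L$ that are not multiples of a short vector. Define
\[
V(q)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(s+u)}{\Gamma(s)}(\pi q)^{-u}e^{u^2}\frac{du}u,\qquad
S_0=\mu\sum_{v\text{ short}}Q_v^{-s},\qquad S_1=\frac{\mu}{\zeta(2s)}\sum_{v\in\mathcal L'}Q_v^{-s}V(Q_v).
\]
By Stirling's formula, $q^jV^{(j)}(q)\ll_{j,A}(1+q/T)^{-A}$.

\begin{lemma}\label{lem:afe}
We have $E_T^*=2\re(S_0+S_1)+O(T^{-1/20})$.
\end{lemma}
\begin{proof}
The function $\mathcal E(u)=\theta(u)E(z,u)$ equals $\pi^{-u}\Gamma(u)\sum_{\mathcal L}Q_v^{-u}$ for $\re u>1$. It has poles only at $0$ and $1$, and $\mathcal E(u)=\mathcal E(1-u)$. Move the contour in $\int_{(1)}\mathcal E(s+u)e^{u^2}du/u$ to $\re u=-1$. This shows that, up to negligible residues,
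\[
E_T^*=2\re\frac\mu{\zeta(2s)}\sum_{v\in\mathcal L}Q_v^{-s}V(Q_v).
\]
The multiples of a short vector $v$ contribute $\mu Q_v^{-s}$ times
\[
\frac1{2\pi i}\int_{(1)}\frac{\zeta(2s+2u)\Gamma(s+u)}{\zeta(2s)\Gamma(s)}(\pi Q_v)^{-u}e^{u^2}\frac{du}u=1+O(Q_v^{1/4}T^{-1/12+\eps}),
\]
as one sees on moving to $\re u=-1/4$. These errors add up to $O(Y^{3/4}T^{-1/12+\eps})$.
\end{proof}

Put $\delta=T^{-1/2+\kappa}$. A \emph{thin cone} $\mathcal C$ is the set of vectors whose direction lies in a given arc of length at most $\delta$. The arc may be a single point. Let $S_{\mathcal C}$ be the part of $S_1$ with $v\in\mathcal C$. We estimate it by van der Corput's method, a familiar tool for Epstein zeta functions (see for instance \cite{Blomer}).

\begin{lemma}[Cancellation in thin cones]\label{lem:cone}
We have $S_{\mathcal C}(z)\ll T^\eps Y^{-1/2}$, uniformly in $\mathcal C$.
\end{lemma}
\begin{proof}
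Primitive vectors of length at most $X$ have directions at least $X^{-2}$ apart. So $\mathcal C$ contains $O(1+\delta X^2)$ of them, and $O(X+\delta X^2)$ lattice vectors of length at most $X$ in all. Estimating trivially, the terms of $S_{\mathcal C}$ with $|v|\le T^{1/2-2\kappa}$ contribute $\ll T^\eps(Y^{-1/2}+T^{-\kappa})$. Those with $|v|>T^{1/2+\kappa}$ are negligible.

The cone contains at most one short vector, and the multiples of that vector make up a thin cone. It therefore suffices to prove that
\begin{equation}\label{eq:dyadic}
\sum_{v\in\mathcal L\cap\mathcal C,\ X<|v|\le2X}Q_v^{-s}V(Q_v)\ll T^{-\kappa}\qquad(T^{1/2-2\kappa}\le X\le T^{1/2+\kappa}).
\end{equation}
By Minkowski's theorem there is a primitive $u$ with $|u|\ll\delta^{-1/2}$ lying within $\delta^{1/2}$ of the axis of $\mathcal C$. Each $v$ in \eqref{eq:dyadic} has $\det(u,v)\ll\delta^{1/2}X$. Hence the sum splits into $O(\delta^{1/2}X)$ progressions $v=v_0+ju$, with $j$ running over an interval.

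Let $L=X/|u|$, so that $T^{1/4-2\kappa}\ll L\le T^{1/2+\kappa}$. On one progression, $Q_v=Q_u|j-\omega|^2$ for some $\omega\in\mathbb C$, where
\[
|j-\omega|\asymp L,\qquad |\mathrm{Im}\,\omega|=|\det(u,v_0)|/Q_u\ll\delta^{1/2}L.
\]
So the $k$th derivative of $T\log Q_v$ in $j$ has size $\asymp\lambda:=TL^{-k}$. Take the least $k\ge3$ with $\lambda\le T^{-1/20}$. Then $k\le5$ and $\lambda\ge T^{-0.51}$. For a subinterval of length $N\ge T^{1/5}$, the bound \eqref{eq:vdc} gives $\sum Q_v^{-iT}\ll NT^{-1/600}$ in each of the cases $k=3,4,5$. Shorter subintervals give $O(T^{1/5})$. By partial summation, the sum in \eqref{eq:dyadic} is
\[
\ll X^{-1}\big((X+\delta X^2)T^{-1/600}+\delta^{1/2}XT^{1/5}\big)\ll T^{2\kappa-1/600}\le T^{-\kappa}.\qedhere
\]
\end{proof}

\section{Polynomial partitioning approach}\label{sec:partition}
\subsection{Separation of frequencies}
A \emph{tuple} is a finite multiset $\vv=\{v_1,\dots,v_k\}$ of elements of $\mathcal P$. We write
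\[
|\vv|=\prod|v_i|,\qquad b_\vv=\sum b_{v_i},\qquad \xi_\vv=\sum\xi_{v_i}.
\]
Fix numbers $\beta_1\ge\dots\ge\beta_K>0$ such that
\begin{equation}\label{eq:cost}
\Lambda:=\sum_{i\le K}\beta_i\log(2i)\le\kappa/200.
\end{equation}
In this section and the next, implied constants may depend on $K$ and the $\beta_i$. For $0\le k\le K$, let $\cA_k$ be the set of $k$-tuples that can be ordered so that $|v_i|^2\le T^{\beta_i}$ for all $i$. Fix a disc $\Omega\Subset\mathbb H$.

\begin{proposition}\label{prop:sep}
For each $z\in\Omega$ outside a set of area $o(1)$, there is a set $\cG\subset\bigcup_k\cA_k$, containing the empty tuple, with the following properties.
\begin{enumerate}
\item[(a)] $\sum_{\vv\in\cA_k\setminus\cG}|\vv|^{-2}\le T^{-3\beta_k/2}$ for $1\le k\le K$.
\item[(b)] If $\vv,\vv'\in\cG$ are distinct, then $\eta=\xi_\vv(z)-\xi_{\vv'}(z)$ satisfies $|\eta|\ge\tau$.
\item[(c)] If moreover the lengths of $\vv$ and $\vv'$ do not differ by exactly $2$, then $\big||\eta|-2\big|\ge\tau$.
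\end{enumerate}
\end{proposition}

The hard case is (b) for tuples of equal length. We lift curves to jet space, as in the tangency bounds of Ellenberg, Solymosi, and Zahl \cite{ESZ} and of Zahl \cite{Zahl1,Zahl2}. We then partition repeatedly with polynomials of bounded degree, as in \cite{ST}.

\subsection{A local lemma}
Fix $n\ge1$. For a real rational function $g$, put
\[
\gamma_g(x)=(x,g(x),g'(x),\dots,g^{(n-1)}(x)).
\]
Let $F(x,u_0,\dots,u_{n-1})$ be a real polynomial. Let $\Sigma(F,g)\subset\mathbb C$ consist of the poles of $g$, together with the zeros of those functions $(\partial_u^aF)\circ\gamma_g$, $a\in\mathbb Z_{\ge0}^n$, that do not vanish identically.

\begin{lemma}\label{lem:local}
Given $n$ and $D$, there is $c_0>0$ with the following property. Let $F\ne0$ and $g_1\ne g_2$ have degree at most $D$, and let $x_0\in\R$ and $\ell>0$. Suppose that the complex disc $|x-x_0|<\ell$ avoids $\Sigma(F,g_1)\cup\Sigma(F,g_2)$. Suppose also that $F$ has a zero on the closed segment joining $\gamma_{g_1}(x_0)$ to $\gamma_{g_2}(x_0)$. Then $g_2-g_1$ has fewer than $n$ zeros in $|x-x_0|\le c_0\ell$, counted with multiplicity.
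\end{lemma}
\begin{proof}
Implied constants here depend only on $n$ and $D$. After an affine change of variables, $x_0=0$ and $\ell=1$. Put
\[
p_a=\frac{(\partial_u^aF)\circ\gamma_{g_1}}{a!},\qquad q_a=\frac{(\partial_u^aF)\circ\gamma_{g_2}}{a!},\qquad A_a=|p_a(0)|.
\]
Each $p_a$ and $q_a$ has bounded degree, and either vanishes identically or has no zero or pole in the unit disc. Hence
\begin{equation}\label{eq:harnack}
|p_a(x)|\asymp A_a,\qquad |q_a(x)|\asymp|q_a(0)|\qquad(|x|\le\tfrac12).
\end{equation}
Since $F\ne0$, some $p_a$ is not identically zero, and so some $A_a$ is positive.

Suppose that $g=g_2-g_1$ has at least $n$ zeros in $|x|\le c_0$. We will choose $H$ large, then $H'$ large in terms of $H$, and then $c_0$ small. As $g$ has $O(1)$ zeros and poles, there is a wide annulus far from all of them. More precisely, there are $r\in[c_0,1/(4H')]$, an integer $m$ with $n\le m\le D$, and a real $C\ne0$ such that
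\[
|g(x)/(Cx^m)-1|\le\tfrac12\qquad(r\le|x|\le2H'r).
\]
Rescaling $g_1$, $g_2$, and $u$, we may take $C=1$. The $m$th Taylor coefficient of $g$ then has modulus at least $1/2$. So Cauchy's inequalities give
\begin{equation}\label{eq:cauchy}
\max_{|x|\le\rho}|g^{(j)}(x)|\asymp\rho^{m-j}\qquad(r\le\rho\le H'r,\quad0\le j<n).
\end{equation}

Put $\omega(a)=\sum_ja_j(m-j)$. Expanding $F$ about $\gamma_{g_1}(0)$ and using its zero on the segment, we find that $A_0\ll\max_{a\ne0}A_ar^{\omega(a)}$. Thus, for $H$ large and $t\in[r,H'r]$, the maximum
\[
\max_aA_aH^{|a|}t^{\omega(a)}
\]
is not attained at $a=0$. Each of the $O(1)$ relevant indices attains the maximum on an interval of $t$, possibly empty. So for $H'$ large, a single index $a\ne0$ attains it throughout some interval $[H^{-2}\rho,H^2\rho]\subset[r,H'r]$.

Choose $j$ with $a_j\ge1$, and put $b=a-\mathbf e_j$, where $\mathbf e_j$ is the $j$th unit vector. We claim that
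\[
A_{a'}\rho^{\omega(a')}\le H^{-1}A_a\rho^{\omega(a)}\qquad(a'\ge b,\ a'\ne a).
\]
If $|a'|>|a|$, compare the two terms at $t=\rho$. Otherwise $a'=b$ or $a'=b+\mathbf e_i$ with $i\ne j$. Then $\omega(a')\ne\omega(a)$, and the claim follows by comparing at one of the endpoints $t=H^{\pm2}\rho$.

By Taylor's formula, \eqref{eq:harnack}, and \eqref{eq:cauchy}, we now have for $|x|\le\rho$
\[
q_b(x)=\sum_{a'\ge b}\binom{a'}{b}p_{a'}(x)\prod_ig^{(i)}(x)^{a_i'-b_i}=a_jp_a(x)g^{(j)}(x)+O(H^{-1}A_a\rho^{m-j}).
\]
For $H$ large this gives $\max_{|x|\le\rho}|q_b(x)|\gg A_a\rho^{m-j}$. On the other hand, $g^{(j)}(0)\ll r^{m-j}\le H^{-2}\rho^{m-j}$, so that $q_b(0)\ll H^{-1}A_a\rho^{m-j}$. This contradicts \eqref{eq:harnack}.
\end{proof}

\subsection{Marking points on the curves}
Fix $y$ and $1\le k\le K$. For $\vv\in\cA_k$ define
\[
g_\vv(x)=\partial_xb_\vv(x+iy)=\sum_{i\le k}\frac{2(x-a_i)}{(x-a_i)^2+y^2},\qquad a_i=-d_i/c_i,
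\]
where a term with $c_i=0$ is zero. Put $N_n=\prod_{n/2<i\le k}T^{\beta_i}$.

\begin{lemma}\label{lem:marks}
Let $1\le n\le4k$. There are sets $\Sigma_n(\vv)\subset\mathbb C$, for $\vv\in\cA_k$, each of cardinality $O(N_n^{6/n})$, with the following property. Suppose that $\vv\ne\vv'$, and that $x_0\in\R$ has distance at least $\ell>0$ from $\Sigma_n(\vv)\cup\Sigma_n(\vv')$. Then $g_\vv-g_{\vv'}$ has fewer than $n$ zeros within $c_0\ell$ of $x_0$, where $c_0>0$ depends only on $K$.
\end{lemma}
\begin{proof}
A $k$-tuple is determined by the poles and residues of $g_\vv$, so $g_\vv\ne g_{\vv'}$.

Let $r=\min(k,\lfloor n/2\rfloor)$. Fix $v_{r+1},\dots,v_k$, and regard $\gamma_{g_\vv}(x)$ as a rational map of the free variables $x,a_1,\dots,a_r$. The Zariski closure of its image is a variety in $\R^{n+1}$ of codimension at least $n/2$, defined by $O(1)$ equations of bounded degree. Varying $v_{r+1},\dots,v_k$ gives a family $\mathcal W_0$ of $O(N_n)$ varieties. They have the same dimension, since they differ by $x$-dependent translations in $u$. Each curve $\gamma_{g_\vv}$ lies on one of them, the case $c_i=0$ being the limit $a_i\to\infty$.

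We build a rooted tree. Each node carries a nonempty family $\mathcal W\subset\mathcal W_0$ and a polynomial $F\ne0$ of degree at most $D$, where $D$ is a large constant. The root carries $\mathcal W_0$.
\begin{itemize}
\item If $|\mathcal W|=1$, the node is a leaf, and we choose $F$ to vanish on the one variety.
\item Otherwise we take $F$ from Proposition \ref{prop:Guth}. Each component of $\{F\ne0\}$ that meets a member of $\mathcal W$ gives a child, which carries the members meeting that component.
\end{itemize}
For $D$ large, a child carries at most $D^{-n/3}|\mathcal W|$ varieties. So the tree has depth at most $3\log|\mathcal W_0|/(n\log D)$.

Say that every $\vv$ \emph{visits} the root, and that $\vv$ visits a child if it visits the parent and $\gamma_{g_\vv}(\R)$ meets the corresponding component. A node visited by $\vv$ carries a variety containing $\gamma_{g_\vv}$. The function $F\circ\gamma_{g_\vv}$ either vanishes identically or has $O(D)$ zeros. Hence $\vv$ visits at most $D^2$ children of any node, and $O(N_n^{6/n})$ nodes in all. Let $\Sigma_n(\vv)$ be the union of the sets $\Sigma(F,g_\vv)$ over those nodes.

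Now consider the segment joining $\gamma_{g_\vv}(x_0)$ to $\gamma_{g_{\vv'}}(x_0)$, and a node visited by both tuples. If its polynomial $F$ has no zero on the segment, then the node is not a leaf, and the segment lies in one component of $\{F\ne0\}$. Both tuples then visit the corresponding child. Starting at the root, we therefore reach a node visited by both tuples whose polynomial has a zero on the segment. Lemma \ref{lem:local} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sep}}
The set of $z$ at which a suitable $\cG$ exists is closed, so we may estimate the area of its complement by Fubini's theorem.

Fix $y$ and $k$, and put $\ell_n=T^{-2\beta_k}N_n^{-6/n}$. At the point $z=x+iy$, we place $\vv\in\cA_k$ in $\cG$ if $\operatorname{dist}(x,\Sigma_n(\vv))\ge\ell_n$ for all $n\le4k$. A given $\vv$ is excluded only for $x$ in a set of measure $O(T^{-2\beta_k})$. Since $\sum_{\cA_k}|\vv|^{-2}\ll(\log T)^k$, Markov's inequality gives (a) outside a set of $x$ of measure $o(1)$, uniformly in $y$.

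Let $\vv,\vv'\in\cG$ be distinct $k$-tuples, and put $g=g_\vv-g_{\vv'}$. After cancelling common terms,
\[
g(x)=G(x+iy)+G(x-iy),\qquad G(z)=\sum_i\frac{n_ic_i}{c_iz+d_i},
\]
with at most $2k$ distinct vectors $(c_i,d_i)$ and with $n_i,c_i$ nonzero integers. The polynomial $G(z)\prod(c_iz+d_i)$ is nonzero and has integer coefficients. So the leading coefficient of $G$ at infinity has modulus at least $\prod|c_i|^{-1}$. Factoring $g$, we obtain
\[
|g(x)|\gg(|\vv||\vv'|)^{-2}\prod_\rho|x-\rho|,
\]
where $\rho$ runs over the complex zeros of $g$. There are fewer than $4k$ of these. By Lemma \ref{lem:marks}, the $n$th nearest to $x$ is at distance at least $c_0\ell_n$. Therefore $|g(x)|\gg T^{-\Theta}$, where
\[
\Theta=2\sum_{i\le k}\beta_i+8k\beta_k+6\sum_{i\le k}\beta_i\sum_{n<2i}\frac1n\le\sum_{i\le k}\beta_i(16+6\log(2i))\le30\Lambda<\frac\kappa4.
\]
As $yg(x)=\re\eta$, this proves (b) for tuples of equal length.

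For the remaining assertions we use a union bound over the $O(T^{4\Lambda})$ pairs of tuples. Since $T^{4\Lambda}\tau^{1/2}=o(1)$, it is enough to show that each pair fails on a set of area $O(\tau^{1/2})$. Let $\Phi=b_\vv-b_{\vv'}$. Then $\Delta\Phi=q$, the difference of the two lengths.

If $q\ne0$, then at each point one of $\Phi_x,\Phi_y$ has gradient $\gg1$. By Lemma \ref{lem:sublevel}, $|\eta|<\tau$ holds on a set of area $O(\tau)$. This finishes (b).

For (c), let $q\ne\pm2$ and put $P=|\eta|^2-4$. Note that $|\eta|$ is the hyperbolic length of the gradient of $\Phi$. Bochner's formula in curvature $-1$ gives
\[
\tfrac12\Delta P=\|\mathrm{Hess}\,\Phi\|^2-|\eta|^2.
\]
Consider a point where $P\ll\tau$ and $|\nabla P|\le\tau^{1/2}$. There the Hessian maps the gradient of $\Phi$ to a vector of size $O(\tau^{1/2})$. Its trace is $q$, so its eigenvalues are $o(1)$ and $q+o(1)$. Thus $\frac12\Delta P=q^2-4+o(1)$, and one of $P_x,P_y$ has gradient $\gg1$. Applying Lemma \ref{lem:sublevel} to $P_x$ and $P_y$, we see that such points have area $O(\tau^{1/2})$. Applying it to $P$ gives the same bound for the points where $P\ll\tau$ and $|\nabla P|>\tau^{1/2}$. \qed

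\section{Mean values near a good point}\label{sec:means}
Put $h=T^{-1/2}$. Call $z_0\in\Omega$ \emph{good} if it admits a set $\cG$ as in Proposition \ref{prop:sep} and
\begin{equation}\label{eq:mass}
h^{-2}\int_{|z-z_0|\le2h}E_T^*(z)^2dx\,dy\le C_0\log T.
\end{equation}
By Propositions \ref{prop:LS} and \ref{prop:sep}, there is an absolute $C_0$ such that, for large $T$, the good points fill at least half the area of $\Omega$.

Fix a smooth probability density $\chi$ supported in the unit disc. For good $z_0$, let $z$ be a random point with density $h^{-2}\chi((z-z_0)/h)$. We write $\mathbb P$ and $\E$ for probability and expectation. Limits are taken along an arbitrary sequence of pairs $(T,z_0)$ with $z_0$ good and $T\to\infty$.

For a $k$-tuple $\vv$, let $e_\vv=\mu^ke^{-iTb_\vv(z)}$. By Lemma \ref{lem:phase} and Proposition \ref{prop:sep}(b), the $e_\vv$ with $\vv\in\cG$ are orthonormal up to negligible errors.

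\subsection{The long sum under a weight}
\begin{lemma}\label{lem:twist}
Let $R=\sum r_\vv e_\vv$, where $\vv$ runs over at most $Y^{1/2}$ members of $\cG$. For fixed $w$ and large $T$,
\[
\E\,|R|^2\big(E_T^*(z_w)-2\re S_0(z_w)\big)^2\le C_1\log T\sum|r_\vv|^2,
\]
where $C_1$ is absolute. In particular, $C_1$ does not depend on $K$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:afe}, we may replace the expression in parentheses by $W=2\re S_1(z_w)$. Distinct short vectors satisfy $|\xi_v-\xi_{v'}|\gg1/Y$. So Lemma \ref{lem:phase} and \eqref{eq:equi} give $\E|S_0(z_w)|^2\le\log T$. Together with \eqref{eq:mass}, this bounds $\E W^2$ by an absolute constant times $\log T$.

Split $R$ according to the length of $\vv$ modulo $3$. At the cost of a factor $3$, we may assume that only one class occurs. Now expand $|R|^2$. The diagonal terms give the stated bound.

For $\vv\ne\vv'$, the vector $\eta=\xi_\vv(z_0)-\xi_{\vv'}(z_0)$ satisfies both (b) and (c) of Proposition \ref{prop:sep}. Expand $W^2$ in $\E(e_\vv\overline{e_{\vv'}}W^2)$ as a sum over $v,v'\in\mathcal L'$ and two signs. By Lemma \ref{lem:phase}, the terms are negligible unless
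\[
|\pm\xi_v(z_0)\pm\xi_{v'}(z_0)-\eta|\le T^{-1/2+\kappa/4}.
\]
Two unit vectors with sum $\eta'\ne0$ must be $\frac12\eta'\pm i\frac{\eta'}{|\eta'|}(1-\frac14|\eta'|^2)^{1/2}$. Near $\eta$, these expressions have Lipschitz constant $O(1/\tau)$. So $v$ and $v'$ are confined to $O(1)$ thin cones, which we may take to be disjoint.

We retain all pairs $v,v'$ from these cones, so that the double sum factors. Lemma \ref{lem:cone} then gives $\E(e_\vv\overline{e_{\vv'}}W^2)\ll T^\eps/Y$. Since $(\sum|r_\vv|)^2\le Y^{1/2}\sum|r_\vv|^2$, the off-diagonal terms contribute $o(\sum|r_\vv|^2)$.
\end{proof}

\subsection{Deleting the exceptional tuples}
Introduce variables $X_v$ for $v\in\mathcal P$. For a polynomial $\cF=\sum c_\vv X^\vv$, define
\[
\cF(z)=\sum_\vv c_\vv e_\vv,\qquad \cF^\flat=\sum_{\vv\in\cG}c_\vv e_\vv,\qquad \|\cF\|^2=\sum_\vv|c_\vv|^2.
\]
By a \emph{linear form} we mean $L=\sum c_vX_v$ with $c_v\ll|v|^{-1}(\log T)^{-1/2}$. A product $L_1\cdots L_k$ of linear forms is \emph{admissible} if $0\le k<K$ and each $L_i$ is supported on $|v|^2\le T^{\beta_{i+1}}$.

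We have no useful bound for $\E|\cF(z)|^2$, because many exceptional tuples could share a frequency. The next lemma shows that this does not affect the limiting distribution.

\begin{lemma}\label{lem:prune}
Let $\cF$ be a linear combination of $O(1)$ admissible products, with bounded coefficients. Then:
\begin{enumerate}
\item[(i)] $\E|\cF^\flat|^2=\|\cF\|^2+o(1)\ll1$;
\item[(ii)] $\cF(z)-\cF^\flat\to0$ in probability;
\item[(iii)] $\E(1_U|\cF^\flat|^2)\to0$ for any events $U$ with $\mathbb P(U)\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to treat one product $\cM_k=L_1\cdots L_k$. At first we assume only that $k\le K$ and that each $L_i$ is supported on $|v|^2\le T^{\beta_i}$. The coefficient of $X^\vv$ in $\cM_k$ is $\ll|\vv|^{-1}(\log T)^{-k/2}$, and it vanishes unless $\vv\in\cA_k$. So (i) follows from orthogonality and Proposition \ref{prop:sep}(a).

Under the same assumption, we claim that
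\begin{equation}\label{eq:step}
\E|L_k(z)\cM_{k-1}^\flat-\cM_k^\flat|^2=o(1).
\end{equation}
Write $L_k=\sum c_vX_v$ and $\cM_{k-1}=\sum m_\vv X^\vv$, and let $\vv v$ denote $\vv$ with $v$ adjoined. The difference in \eqref{eq:step} equals
\[
\sum_vc_ve_v\sum_{\vv\in\cG,\ \vv v\notin\cG}m_\vv e_\vv\ -\sum_{\vv\notin\cG,\ \vv v\in\cG}c_vm_\vv e_{\vv v}.
\]
A $k$-tuple can be written as $\vv v$ in at most $k$ ways. By orthogonality, the second sum has mean square $\ll\sum_{\vv\notin\cG}|m_\vv|^2+o(1)=o(1)$. In the first sum, apply Cauchy--Schwarz to the $O(T^{\beta_k})$ values of $v$, and then use orthogonality in $\vv$. Up to a negligible error, its mean square is
\[
\ll T^{\beta_k}\sum_{\vv'\in\cA_k\setminus\cG}|\vv'|^{-2}\le T^{-\beta_k/2}.
\]
This proves \eqref{eq:step}. The case $k=1$ shows that $\E|L_i(z)|^2\ll1$ for each $i$. Part (ii) now follows from \eqref{eq:step} by induction on $k$.

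We also prove (iii) by induction, the case $k=0$ being clear. If $\cM_k$ is admissible, then (i) and \eqref{eq:step} apply to the longer product $\cM_kL_k$. Hence $\E|L_k(z)\cM_k^\flat|^2\ll1$. Split according to whether $|L_k(z)|>A$ or $|L_k(z)|\le A$, and use \eqref{eq:step} in the second case. This gives
\[
\E(1_U|\cM_k^\flat|^2)\le O(A^{-2})+2A^2\,\E(1_U|\cM_{k-1}^\flat|^2)+o(1).
\]
Let $T\to\infty$ and then $A\to\infty$.
\end{proof}

\section{Completion of the proof, and choice of parameters}
We now prove Theorem \ref{thm:main}. Truncating the Fourier--Bessel series of $f$, we find $a>0$ and a trigonometric polynomial $\phi$ with $\int|\phi|^2d\xi=1$ such that
\begin{equation}\label{eq:target}
\|f-a\re\widehat\phi\|_{C^1(B)}<\eps/2,\qquad\text{where}\quad \widehat\phi(w)=\int\phi(\xi)e^{-i\langle\xi,w\rangle}d\xi.
\end{equation}

\subsection{Parameters}
Let $J$ be a large integer, and put $\lambda=(\log J)^{-2/3}$, $\alpha_0=\beta$, and $\alpha_{J+1}=0$. For $1\le j\le J$, put
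\[
\alpha_j=\frac{\lambda^2}{j^24^j},\qquad t_j=2^j,\qquad k_j=4t_j^2,\qquad \sigma_j=\Big(\frac3\pi(\alpha_j-\alpha_{j+1})\Big)^{1/2}.
\]
Then $\sum_j\sigma_j\le1$, while
\begin{equation}\label{eq:shift}
M_0:=\sum_{j=1}^J\sigma_jt_j\gg\lambda\log J=(\log J)^{1/3}.
\end{equation}

Let the sequence $(\beta_i)$ consist of two copies of $\beta$, followed by $2k_j$ copies of $\alpha_j$ for $j=1,\dots,J$ in turn. The copies of $\alpha_j$ have indices $i\ll4^j$. Therefore $\Lambda=\beta\log8+O(\lambda^2\log J)$, and \eqref{eq:cost} holds for large $J$. Also $\sum k_j\alpha_j\ll\lambda^2$, so we may assume that $\sum k_j\alpha_j\le\beta/3$. The implied constants in this subsection are absolute.

\subsection{The resonator}
For $0\le j\le J$, let $\mathcal V_j$ be the block of $v\in\mathcal P$ with $T^{\alpha_{j+1}}<|v|^2\le T^{\alpha_j}$. We add the two unit vectors to $\mathcal V_J$, so that the blocks partition the short vectors. With $Q_v$ and $\xi_v$ evaluated at the good point $z_0$, define
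\[
L_w=\sum_{v\text{ short}}\frac{e^{-i\langle\xi_v,w\rangle}X_v}{\sqrt{Q_v\log T}},\qquad
Z_j=\frac1{\sigma_j}\sum_{v\in\mathcal V_j}\frac{\overline{\phi(\xi_v)}X_v}{\sqrt{Q_v\log T}},\qquad
\cR=\prod_{j=1}^J\sum_{i=0}^{k_j}\frac{(t_jZ_j)^i}{i!}.
\]
For fixed $w$, Taylor's formula gives
\begin{equation}\label{eq:linearize}
S_0(z_w)=\sqrt{\log T}\,L_w(z)+O(hY^{1/2}).
\end{equation}

Put $\cF_w=(L_w-M_0\widehat\phi(w))\cR$. Split $L_w$ into blocks, and order the factors of each product by block index. Then $\cR$, $\cR^2$, and $\cF_w$ all become combinations of admissible products. Moreover, $\cR$ has $O(T^{\beta/3})$ monomials, so Lemma \ref{lem:twist} applies to $R=\cR^\flat$.

The quantity $\|\cF\|^2$ is the mean square of $\cF$ when the $X_v$ are independent and uniform on the unit circle. In that model, the coefficients of our linear forms tend to zero uniformly. By the central limit theorem and Khintchine's inequality, $(Z_1,\dots,Z_J,L_w)$ converges with all moments to a circular complex Gaussian vector. Its covariances are given by \eqref{eq:equi}. In the limit, the $Z_j$ are independent standard Gaussians, and
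\[
L_w-M_0\widehat\phi(w)=\widehat\phi(w)\sum_j\sigma_j(Z_j-t_j)+N_w,
\]
where $N_w$ is independent of the $Z_j$ and has variance at most $1$. In particular, $\varrho=\lim\|\cR\|\ge1$ and $\varrho'=\lim\|\cR^2\|$ exist and depend only on $J$.

Let $Z$ be a standard complex Gaussian. On polynomials in $Z$, differentiation is adjoint to multiplication by $Z$, and their commutator is the identity. For $p=\sum_{i\le k}(tZ)^i/i!$ with $k=4t^2$, it follows that
\[
\|(Z-t)p\|_2^2=\|p\|_2^2+\|p'-tp\|_2^2=\|p\|_2^2+\frac{t^{2k+2}}{k!}\le2\|p\|_2^2,
\]
because $t^{2k+2}/k!\le\frac k4(e/4)^k\le1$. Since $|\widehat\phi|\le1$, the triangle inequality gives
\begin{equation}\label{eq:resonance}
\lim\|\cF_w\|\le\Big(1+\sqrt2\sum_j\sigma_j\Big)\varrho\le3\varrho.
\end{equation}

\subsection{Passage to the limit}
Consider the random function
\[
U(w)=\frac{E_T^*(z_w)}{\sqrt{\log T}}-2M_0\re\widehat\phi(w).
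\]
By \eqref{eq:mass}, its first term has bounded mean square, uniformly for $w$ in compact sets. That term is annihilated by $(1+w_2/T)^2(\partial_1^2+\partial_2^2)+1+\frac1{4T^2}$. Interior elliptic estimates therefore show that $(R,U)$ is tight in $\mathbb C\times C^1_{\rm loc}(\R^2)$. Pass to a subsequence along which it converges in distribution to $(R_\infty,U_\infty)$. Almost surely, $U_\infty$ solves the Helmholtz equation.

Parts (i) and (iii) of Lemma \ref{lem:prune} give $\E|R_\infty|^2=\varrho^2$. By part (ii), both
\[
R^2-(\cR^2)^\flat\qquad\text{and}\qquad\big(L_w(z)-M_0\widehat\phi(w)\big)R-\cF_w^\flat
\]
tend to zero in probability. The first statement and Fatou's lemma give $\E|R_\infty|^4\le\varrho'^2$. The second statement and \eqref{eq:linearize} show that, up to a term tending to zero in probability,
\[
|RU(w)|\le2|\cF_w^\flat|+\frac{|R|\,|E_T^*(z_w)-2\re S_0(z_w)|}{\sqrt{\log T}}.
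\]
By \eqref{eq:resonance}, Lemma \ref{lem:twist}, and Fatou's lemma, we have $\E|R_\infty U_\infty(w)|^2\le(6+\sqrt{C_1})^2\varrho^2$ for every $w$. Integrate this over a disc larger than $B$, and apply the elliptic estimate again. We obtain
\[
\E\,|R_\infty|^2\|U_\infty\|_{C^1(B)}^2\le C_B\varrho^2,
\]
where $C_B$ depends only on $B$, and not on $J$.

The event $\|U_\infty\|_{C^1(B)}^2<2C_B$ therefore contributes at least $\varrho^2/2$ to $\E|R_\infty|^2$. By Cauchy--Schwarz, it has probability at least $2c_J$, where $c_J=\varrho^4/(8\varrho'^2)$. The condition defining the event is open, and the sequence of pairs $(T,z_0)$ was arbitrary. So for all large $T$ and all good $z_0$,
\[
\mathbb P\big(\|U\|_{C^1(B)}^2<2C_B\big)\ge c_J.
\]

The function $U$ depends on $z$ but not on $z_0$. Integrating over the good points $z_0$, we find that $\|U\|_{C^1(B)}^2<2C_B$ on a subset of $\Omega$ of area at least $\frac13c_J\area(\Omega)$. Finally, put $M=2M_0/a$. By \eqref{eq:shift}, we can fix $J$ so large that $\sqrt{2C_B}/M<\eps/2$. In view of \eqref{eq:target}, Theorem \ref{thm:main} follows. \qed

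\section{Nodal domains and sign changes of the Eisenstein series}
\subsection{Proof of Theorem \ref{thm:nodal}}
Choose finitely many discs in $\mathbb H$ whose closures embed disjointly in $\Omega$ and which cover at least half its area. Apply Theorem \ref{thm:main} to each of them, with $f(w)=J_0(|w|)$, $B=\{|w|\le4\}$, and $\eps=1/3$.

We have $J_0(0)=1$ and $J_0(4)<-1/3$. So if $z$ is one of the points provided by that theorem, then $E_T^*$ is positive at $z$ and negative on the circle of radius $4y/T$ about $z$. The nodal domain of $z$ thus has hyperbolic area $O(T^{-2})$, with an absolute constant, and it lies in $\Omega$ once $T$ is large. These domains cover an area $\gg\area(\Omega)$, so there are $\gg\area(\Omega)T^2$ of them. \qed

\subsection{Proof of Theorem \ref{thm:sign}}
We regard all functions as functions of $u$ through $z=iy=ie^u$, and write $f(u)=E_T^*(ie^u)$. The vectors $(c,d)$ and $(c,-d)$ now give the same wave, with frequency
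\[
\omega_v=\partial_ub_v=\mathrm{Im}\,\xi_v=\frac{c^2y^2-d^2}{c^2y^2+d^2}.
\]
Let $a$ and $\Phi$ be as in Lemma \ref{lem:phase}, with $h=T^{-1/2}$ and centre $u_0$, and suppose that $|\Phi'(u_0)|\le0.9$. The vectors $v$ with $|\omega_v(u_0)\pm\Phi'(u_0)|\le T^{-1/2+\kappa/2}$ lie in $O(1)$ thin cones. So Lemmas \ref{lem:phase}, \ref{lem:afe}, and \ref{lem:cone} give
\begin{equation}\label{eq:axis}
\int a\,(f-2\re S_0)\,e^{iT\Phi}du\ll hT^\eps Y^{-1/2}.
\end{equation}

\emph{Part (1).} Choose $y_0=e^{u_0}$ in the middle third of $I$, at distance $\gg Ch$ from the finitely many numbers $d/c$ and $\sqrt{d/c}$ with $1\le c,d\le100$. Let $\psi\ge0$ be a bump of radius $h$ about $u_0$, with integral $1$. We compare
\[
I_0=\int\psi f\,du\qquad\text{and}\qquad I_1=\int\psi fe^{iTb_{(1,1)}}du.
\]
Since $0\le\omega_{(1,1)}\le0.8$, the estimate \eqref{eq:axis} lets us replace $f$ by $2\re S_0$ in both integrals, with error $o(1)$.

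A short vector $v$ contributes negligibly to $I_0$ unless $\omega_v(u_0)$ is within $T^{-1/4}$ of $0$. It contributes negligibly to $I_1$ unless $\omega_v(u_0)$ is within $T^{-1/4}$ of $\pm\omega_{(1,1)}(u_0)$. Each of these three conditions holds for at most one pair $(c,\pm d)$.

The pair $(1,\pm1)$ gives $I_1$ a term of modulus $2(y_0+1/y_0)^{-1/2}+o(1)>1.09$. The other two conditions force $|d/c|$ to be close to $y_0$ or $y_0^2$. If such a vector has $|v|>100$, each of its terms has modulus at most $\max Q_v^{-1/2}<0.02$. If $|v|\le100$, the phase has derivative $\gg Ch$ by the choice of $y_0$, so the term is $O(1/C)$ by Lemma \ref{lem:phase}.

For large $C$ we conclude that $|I_0|<0.1$ and $|I_1|>1$. If $f$ had constant sign on the support of $\psi$, we would have $|I_1|\le|I_0|$. So $f$ changes sign there.

\emph{Part (2).} Subdividing $I$, we may assume that $|I|\asymp\ell:=T^{-\nu}$. Take $g=\psi f$ as in Proposition \ref{prop:JY}, with $\psi$ supported in $\log I$. Then $\|g\|_2^2\ll\ell\log T$. We first bound $\|g\|_1$ from below.

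Let $P=\mu\sum Q_v^{-s}$, summed over the primitive $v=(c,d)$ with $1\le c\le d\le2c$ and $|v|^2\le Y^{1/2}$. These vectors satisfy $|\omega_v|\le0.8$. By \eqref{eq:axis} and a partition of unity,
\[
\int g\overline P\,du=\int\psi(S_0+\overline{S_0})\overline P\,du+O(\ell T^\eps Y^{-1/4}).
\]
Expand the integral on the right, and also $\int_{\log I}|P|^4du$. Each phase $\Phi$ that occurs is a signed sum of at most four functions $b_v$. Considering poles in $y^2$, we see that $\Phi'$ vanishes identically only on the diagonal.

Off the diagonal, $\Phi'$ is a nonzero integer polynomial in $y^2$ of degree at most $4$, divided by a quantity of size $O(Y^4)$. So $|\Phi'|\le T^{-4/5}$ holds only on a set of measure $O(YT^{-1/5})$. By the first derivative test, the off-diagonal terms total $O(Y^2T^{-1/5})=o(\ell)$. The diagonal terms then give
\[
\Big|\int g\overline P\,du\Big|\gg\ell\log T,\qquad\int_{\log I}|P|^4du\ll\ell(\log T)^2.
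\]
By H\"older's inequality, $\int|gP|\le\|g\|_1^{1/2}\|g\|_2^{1/2}\|P\|_{L^4(\log I)}$. Hence $\|g\|_1\gg\ell\sqrt{\log T}$.

We finish with Littlewood's averaging argument \cite{Littlewood}, which is also used in \cite{Ki,KKL}. For fixed $N$, put $A_Ng(u)=N^{-1}\sum_{0\le n<N}g(u+n/T)$. Proposition \ref{prop:JY} and the bound $J_0(n)\ll n^{-1/2}$ give $\|A_Ng\|_2^2\ll N^{-1/2}\ell\log T$ for large $T$.

Suppose that $f$ has $m$ sign changes in $\log I$. Then $|A_Ng|=A_N|g|$ outside a set of measure at most $mN/T$. By Cauchy--Schwarz,
\[
\ell\sqrt{\log T}\ll\int A_N|g|\,du\ll N^{-1/4}\ell\sqrt{\log T}+\Big(\frac{mN}T\Big)^{1/2}(\ell\log T)^{1/2}.
\]
Taking $N$ to be a large constant gives $m\gg\ell T$. \qed

\end{document}
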